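\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\par\noindent\textit{#1:} }{\hfill$\Box$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathrm{p}}

\begin{document}

\title{First Order Phase Transitions of Quantum Lattice Systems\\ with Kac Interactions of Finite Range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The fate of mean--field phase transitions at finite interaction range is analyzed for quantum spins and lattice fermions in dimension $d\ge2$. We add an attractive Kac interaction of range $R$ to an arbitrary translation invariant Hamiltonian of finite range. We prove that a first order transition between finitely many mean--field phases is a true first order transition for every large $R$. This holds at all temperatures, zero included. No spectral gap, decay of correlations, symmetry or reflection positivity is required. The order parameter may have non--commuting components, and the phases may be continuously degenerate. We deduce van der Waals condensation for general quantum lattice gases, a density jump in the weakly attractive Fermi gas on the square lattice, and the persistence of the superconductor--Mott insulator transition of the BCS--Hubbard model. The proof combines a finite volume substitute for St{\o}rmer's theorem with trial states made of copies of one state, and with a Peierls estimate in a domain of optimal shape.\\[1ex]
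{\small\textit{Keywords:} Kac potentials -- First order phase transitions -- Lattice fermions -- Approximating Hamiltonian -- Equilibrium states -- Contours}
\end{abstract}

\section{Introduction}

The idea that a weak attraction of long range makes a gas condense goes back to the thesis of van der Waals in 1873. It became a theorem in the sixties. Kac, Uhlenbeck and Hemmer \cite{KUH}, and then Lebowitz and Penrose \cite{LP}, recovered the van der Waals--Maxwell isotherms by sending the range of the attraction to infinity after the thermodynamic limit. Lieb \cite{Lieb} extended this to quantum particles. In these results the phase transition belongs to the limit, and it can be an artefact: in one dimension and at positive temperature it is absent at every finite range. Whether it is present \emph{before} the limit when $d\ge2$ is a separate problem.

For classical systems this problem has been solved in a number of models. These include the Ising model \cite{CP,BZ}, the Potts model \cite{GM}, and the continuum fluid of Lebowitz, Mazel and Presutti \cite{LMP}; see the monograph \cite{Pre}. In the absence of a symmetry, these proofs use Pirogov--Sinai theory and need decay of correlations within each phase. Other classical results rely on a reflection positive choice of the interaction \cite{BCC,HJLP}.

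Much less is known for quantum systems. Quantum Pirogov--Sinai theory \cite{BKU,DFF} treats small perturbations of classical Hamiltonians. Chessboard estimates apply to large reflection positive spins \cite{BCS}, and the fluid of \cite{LMP} has been quantized with Boltzmann statistics \cite{BKMP}. None of these methods reaches a Fermi sea. The work closest to ours is that of Bru, de Siqueira Pedra and Rodrigues Alves \cite{BPA}. They identify the Kac limit of the pressure and of the equilibrium states for general lattice fermions, and they point out that a first order transition of the limit need not imply one at finite range. To our knowledge this question has remained open.

The present paper answers it for attractive interactions. Each site of $\Z^d$, $d\geq 2$, carries finitely many fermionic modes or a finite dimensional spin. For spins, every observable and every state is called even. We study the Hamiltonians
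\begin{equation}\label{H}
\mathrm H_\Lambda:=\sum_{X\subset\Lambda}\Phi_X-\gamma\sum_{x,y\in\Lambda}J_R(x-y)\,P_x\cdot P_y ,\qquad \gamma>0 .
\end{equation}
The \emph{reference interaction} $\Phi$ is even, self--adjoint and translation invariant, with range at most some fixed $r_0$. It is otherwise arbitrary. Such interactions form a finite dimensional space, on which we fix a norm. The \emph{order parameter} $P=(P^1,\dots,P^n)$ consists of even self--adjoint one--site observables of norm at most one, which need not commute. Finally,
\[
J_R(x):=j(x/R)\Big/\sum_{z\in\Z^d}j(z/R),
\]
where $j\ge0$ is continuous, even and compactly supported, with $j(0)>0$. Thus (\ref{H}) has finite range for every $R$.

Our starting point is the analysis of the strong coupling BCS--Hubbard model by Bru and de Siqueira Pedra \cite{BP}, which builds on \cite{Sto,PRV,Bog}. They decompose an arbitrary permutation invariant state into states in which the order parameter is a number, without changing its free energy. Each component is then compared with an approximating Hamiltonian, and the optimal states are obtained by copying one local state over the lattice. Both operations are exact only for infinite range. We show that they can be carried out locally, with an error proportional to the size of an \emph{interface} and not to the volume. This replaces the cluster expansions of Pirogov--Sinai theory. Our results can be summarized as follows:

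\begin{itemize}
\item Near a point where finitely many mean--field phases coexist, the model (\ref{H}) with large $R$ always has an equilibrium state close to a \emph{single} one of them.
\item Along a path that crosses a mean--field first order transition, two equilibrium states of (\ref{H}) coexist for some value of the parameter. The temperature may be zero.
\item For a scalar order parameter and all but countably many $\gamma$, \emph{every} van der Waals transition occurs at finite range, whatever $\Phi$ is.
\item The phases may be continuously degenerate. In particular, the superconductor--Mott insulator transition of \cite{BP} survives a finite pairing range together with a small kinetic energy.
\end{itemize}

Several ingredients are borrowed. The coarse graining is that of \cite{LP}, and labelled contours come from Pirogov--Sinai theory \cite{Zah}. Conditioning by a slowly varying weight is modelled on Agmon's estimates \cite{Agm}. We also use Matheron's dead leaves tiling \cite{Mat} and Shearer's entropy inequality \cite{CGFS}.

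Section \ref{s2} describes the Kac limit, and Section \ref{s3} states the results at finite range. Section \ref{s4} discusses their scope. The proofs are given in Section \ref{s5}, apart from some explicit variational problems, which are treated in Section \ref{s6}. Section \ref{s7} is an appendix on the standard facts that we use.

\section{Pressure and gap equation in the Kac limit}\label{s2}

Let $E_1$ be the weak$^*$--compact convex set of translation invariant states. At temperature $T\ge0$, the free energy density of $\omega\in E_1$ for the interaction $\Phi$ is
\[
\mathfrak F_\Phi(\omega):=\sum_{X\ni0}|X|^{-1}\omega(\Phi_X)-T\tilde S(\omega),
\]
where $\tilde S$ is the entropy density. The pressure of (\ref{H}) is
\begin{equation}\label{pR}
\p_R(\Phi,T):=-\min_{\omega\in E_1}\Big\{\mathfrak F_\Phi(\omega)-\gamma\sum_xJ_R(x)\,\omega(P_0\cdot P_x)\Big\}.
\end{equation}
The minimizers are the \emph{equilibrium states}. At $T=0$ they are the translation invariant ground states.

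The approximating Hamiltonian replaces the Kac term by the field $-2\gamma c\cdot P_x$, with $c\in\mathbb R^n$. Its pressure is
\[
p(c):=-\min_{\omega\in E_1}\{\mathfrak F_\Phi(\omega)-2\gamma c\cdot\omega(P)\},
\]
and $\Omega(c)$ denotes the set of minimizers. Put
\begin{equation}\label{G}
\p_\infty:=\max_c\{p(c)-\gamma|c|^2\},\qquad G(c):=\p_\infty+\gamma|c|^2-p(c)\ge0,\qquad \M:=\{G=0\}.
\end{equation}
The function $G$ is continuous. If $c\in\M$ and $\omega\in\Omega(c)$, then for all $c'$
\[
2\gamma(c'-c)\cdot\omega(P)\le p(c')-p(c)\le\gamma(|c'|^2-|c|^2).
\]
This gives the \emph{gap equation}
\begin{equation}\label{gap}
\omega(P)=c .
\end{equation}
In particular $\M\subset[-1,1]^n$. The next statement is known in substance \cite{Lieb,BPA}, and it comes out of our estimates on the way.

\begin{theorem}[Kac limit]\label{kac}\mbox{}\\
Let $R\to\infty$ and $(\Phi',T')\to(\Phi,T)$. Then $\p_R(\Phi',T')\to\p_\infty$. Every weak$^*$ limit point of equilibrium states lies in the closed convex hull of $\bigcup_{c\in\M}\Omega(c)$.
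\end{theorem}

This theorem allows the limit to be a mixture of several phases. Such a limit would arise if the equilibrium state were unique and consisted of large domains of these phases. The difficulty is to exclude this possibility. We do so under the following hypothesis on $(\Phi,T)$.

\medskip
\noindent\textbf{(H)} \textit{The set $\M$ is a disjoint union of compact sets $\M_1,\dots,\M_q$, called wells, with $2\le q<\infty$. Any two points of a well are joined inside it by a path of uniformly bounded length.}
\medskip

Points, circles and spheres are admissible wells. No lower bound on the growth of $G$ near $\M$ is assumed. The \emph{phase} $\Omega_i$ is the closed convex hull of $\bigcup_{c\in\M_i}\Omega(c)$. The phases are pairwise disjoint, see Lemma \ref{sep}.

\section{Phase diagram at finite interaction range}\label{s3}

\subsection{Existence of a first order phase transition}

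\begin{theorem}[Selection of a single phase]\label{main}\mbox{}\\
Let $d\ge2$ and $T\geq0$, and assume (H) at $(\Phi,T)$. For each $i$, let $\OO_i$ be a weak$^*$ neighborhood of $\Omega_i$ in $E_1$. Then there are $R_0<\infty$ and a neighborhood $\mathcal N$ of $(\Phi,T)$ with the following property. For all $R\ge R_0$ and $(\Phi',T')\in\mathcal N$, the model (\ref{H}) has an equilibrium state in $\OO_1\cup\dots\cup\OO_q$.
\end{theorem}

Consider a continuous path $(\Phi_t,T_t)$, $|t|\le1$, with $(\Phi_0,T_0)=(\Phi,T)$. We say that it \emph{crosses the transition} if there are disjoint sets $I_-,I_+\subset\{1,\dots,q\}$ such that, as $t\to0^\pm$, the sets $\M(\Phi_t,T_t)$ accumulate only in $\bigcup_{i\in I_\pm}\M_i$. This is the usual meaning of a first order transition in mean--field theory.

\begin{theorem}[First order phase transition]\label{first}\mbox{}\\
In the setting of Theorem \ref{main}, take a path that crosses the transition, and let $\epsilon>0$. There are $R_0<\infty$ and $\epsilon'>0$ such that the following holds for every $R\ge R_0$ and every continuous path within uniform distance $\epsilon'$ of the given one. At some $t\in[-\epsilon,\epsilon]$, the model (\ref{H}) has two distinct equilibrium states, which belong to $\OO_i$ and $\OO_{i'}$ with $i\ne i'$.
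\end{theorem}

The two states approximate two different mean--field phases in all local correlation functions. Hence the pressure is not differentiable at this point, and the jumps do not vanish as $R\to\infty$.

\subsection{Condensation of quantum lattice gases}

Let $n=1$, with $P$ for instance a multiple of the particle number. Replace $\Phi$ by $\Phi-\mu P$. If $p_0(\nu)$ is the pressure of the interaction $\Phi-\nu P$ alone, then $p(c)=p_0(\mu+2\gamma c)$.

\begin{theorem}[van der Waals transition]\label{vdw}\mbox{}\\
Fix any $\Phi$, $P$, $T\ge0$ and $d\ge2$. For all but countably many $\gamma>0$ the following holds. If $\M$ has more than one point at $\mu=\mu_0$, then it has exactly two, $c_-<c_+$. In that case, for all large $R$, the pressure $\p_R$ is not differentiable in $\mu$ at some point $\mu_R$. As $R\to\infty$, $\mu_R\to\mu_0$ and the left and right derivatives at $\mu_R$ tend to $c_-$ and $c_+$.
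\end{theorem}

Such a $\mu_0$ exists whenever $\nu^2/(4\gamma)-p_0(\nu)$ is not convex. This is the case for all large $\gamma$, unless $P$ is a multiple of the identity. The theorem applies to the Hubbard model at any coupling, although the phase diagram of that reference system is unknown. The attraction can also be weak.

\begin{corollary}[Transition between two Fermi seas]\label{fermi}\mbox{}\\
Let $d=2$, $T=0$ and $P=(n_\uparrow+n_\downarrow)/2$. Let $\Phi$ be the kinetic energy with dispersion $-2(\cos k_1+\cos k_2)-4t'\cos k_1\cos k_2$, where $|t'|<1/2$. For all small $\gamma>0$ outside a countable set,  and all large $R$, the density of (\ref{H}) jumps at some chemical potential. There, two ground states coexist which converge, as $R\to\infty$, to Fermi seas with two different Fermi levels inside the band.
\end{corollary}

\subsection{Superconductor--Mott insulator phase transition}

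Let $b_x:=a_{x,\downarrow}a_{x,\uparrow}$ and $P:=\big((b+b^*)/2,\,(b-b^*)/(2i)\big)$. The Kac term is then the BCS interaction
\[
-\frac\gamma2\sum_{x,y}J_R(x-y)\,(b_x^*b_y+b_xb_y^*).
\]
Let $\Phi_\mu$ be the one--site interaction $-\mu(n_\uparrow+n_\downarrow)+2\lambda n_\uparrow n_\downarrow$, as in \cite{BP}.

\begin{theorem}[Density jump in the BCS--Hubbard model]\label{mott}\mbox{}\\
Let $d\ge2$, $0<2\lambda<\gamma<4\lambda$, $x_1:=(\gamma\lambda-\gamma^2/4)^{1/2}$ and $\epsilon>0$. There are $R_0<\infty$ and $\epsilon'>0$ with the following property. Let $R\ge R_0$ and $0\le T\le\epsilon'$, and add to $\Phi_\mu$ any interaction of norm at most $\epsilon'$, for instance a hopping term. Then, at some $\mu$ with $|\mu-\lambda-x_1|\le\epsilon$, there are two equilibrium states whose electron densities are within $\epsilon$ of $1$ and of $1+2x_1/\gamma$.
\end{theorem}

\section{Concluding remarks}\label{s4}

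\noindent\textbf{1.} Theorem \ref{mott} does not assert off--diagonal long range order. It also holds for $d=2$ and $T>0$, where the gauge symmetry cannot be broken. The transition concerns the modulus of the pairing field.

\medskip
\noindent\textbf{2.} The kinetic energy need not be small in Theorem \ref{first}. For free fermions with a Zeeman field and the BCS order parameter, $p(c)$ is a real analytic function of $|c|^2$ when $T>0$. Then $\M$ is a finite union of circles, one of which may be a point. Every crossing of a first order transition of this BCS theory is therefore covered.

\medskip
\noindent\textbf{3.} We do not prove that the transition point is unique, and $R_0$ is not explicit. Kernels $j$ that change sign, continuum systems, and ground states in one dimension are not treated.

\section{Mathematical foundations of the finite range results}\label{s5}

We fix $(\Phi,T)$, to which $p$, $G$ and $\M$ refer. The model (\ref{H}) is taken at $(\Phi',T')$, and we write $\p':=\p_R(\Phi',T')$. All states are even, and local states are identified with density matrices. The restriction of $\sigma$ to $A$ is $\sigma_A$, and $S$ is the von Neumann entropy.

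Constants $C$ depend only on $d,r_0,j,\gamma,P$ and $(\Phi,T)$. We shall use auxiliary parameters $\delta$, $K$ and $a$, chosen in this order, and $C$ never depends on them. The symbol $o(1)$ refers to the limit $R\to\infty$, $(\Phi',T')\to(\Phi,T)$ with these parameters fixed. It is uniform in regions, states and outcomes, and $o(|B|)$ means $o(1)|B|$.

\subsection{Local decomposition of states}

Divide $\Z^d$ into cubic \emph{cells} $Q$ of side $\ell:=\lfloor\sqrt R\rfloor$. Put
\[
m_Q:=\ell^{-d}\sum_{x\in Q}P_x,\qquad \bar J_{QQ'}:=\ell^{-d}\sum_{x\in Q,\,y\in Q'}J_R(x-y).
\]
The matrix $\bar J$ is symmetric and stochastic. Writing $|m|^2:=\sum_\alpha(m^\alpha)^2$, we regroup the interaction into three kinds of terms:
\begin{itemize}
\item the \emph{cell terms} $\sum_{X\subset Q}\Phi'_X-\gamma\ell^d|m_Q|^2$;
\item the \emph{gradient terms} $\frac\gamma2\ell^d\bar J_{QQ'}|m_Q-m_{Q'}|^2\ge0$, one for each ordered pair of cells;
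\item the \emph{remainders}, which are the $\Phi'_X$ with $X$ not contained in a cell, and the operators $-\gamma(J_R(x-y)-\ell^{-d}\bar J_{QQ'})P_x\cdot P_y$ with $x\in Q$, $y\in Q'$.
\end{itemize}
Every term has diameter at most $CR$ and, for large $R$, meets at most $2^d$ cells. Since $j$ is uniformly continuous, the remainders meeting a given cell have total norm $o(\ell^d)$. They are kept in the Hamiltonian, because an error proportional to the volume would destroy the argument.

For a finite union $A$ of cells, let $H_A$ be the sum of the terms supported in $A$, and let
\[
F_A(\sigma):=\sigma(H_A)-T'S(\sigma_A)+\p'|A| .
\]
At fixed $R$, the operators $H_A$ and $\mathrm H_A$ differ by a boundary term. Along growing cubes we thus have
\begin{equation}\label{zero}
|\Lambda|^{-1}\min_\sigma F_\Lambda(\sigma)\to0 .
\end{equation}
The entropy is subadditive and the gradient terms are positive. Hence, for $B\subset A$,
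\begin{align}
F_A(\sigma)&\ge F_{A\setminus B}(\sigma)+F_B(\sigma)-o(|B|),\label{cut}\\
F_B(\sigma)&\ge\sum_{Q\subset B}F_Q(\sigma)+\frac\gamma2\ell^d\sum_{Q,Q'\subset B}\bar J_{QQ'}\,\sigma(|m_Q-m_{Q'}|^2)-o(|B|).\label{cells}
\end{align}

The operators $m_Q^\alpha$, the energy $\ell^{-d}\sum_{X\subset Q}\Phi'_X$, and the cell average of any fixed even local observable are bounded, and their commutators are $O(\ell^{-d})$. Along any sequence $R\to\infty$, they therefore generate a commutative subalgebra of the $C^*$--algebra of bounded sequences modulo null sequences. Consequently, identities and inequalities between fixed continuous functions hold for these operators up to $o(1)$ in norm. The same is true for two cells together. We call this \emph{asymptotic commutativity}.

Let $1/a\in\mathbb N$ and $\mathcal Y:=a\Z\cap[-1,1]$. For $z\in\mathcal Y$, $t\in[-1,1]$ and $y\in\mathcal Y^n$, define
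\[
v_z(t):=\Bigg(\frac{e^{-(t-z)^2/a^2}}{\sum_{z'\in\mathcal Y}e^{-(t-z')^2/a^2}}\Bigg)^{1/2},\qquad V_{Q,y}:=v_{y^1}(m^1_Q)\cdots v_{y^n}(m_Q^n).
\]
Then $\sum_yV_{Q,y}^*V_{Q,y}=\mathbf 1$, and $\|V_{Q,y}^{-1}\|$ is bounded in terms of $a$ and $n$. Moreover,
\begin{equation}\label{gauss}
v_z(t)^2\le e^{1/4}\,e^{-(t-z)^2/a^2}.
\end{equation}

For a \emph{profile} $y=(y_Q)_{Q\subset B}$ and a state $\sigma$, put
\[
V_y:=\prod_{Q\subset B}V_{Q,y_Q},\qquad \pi(y):=\sigma(V_y^*V_y),\qquad \sigma_y:=V_y\sigma V_y^*/\pi(y).
\]
We write $Y$ for the random profile with law $\pi$, and speak of \emph{measuring} $B$. Even operators in different cells commute, so these laws are consistent as $B$ varies. For a fixed function $u$, let $\hat u(Q):=\sum_yu(y)V_{Q,y}^*V_{Q,y}$.

The next lemma takes the place of St{\o}rmer's theorem. Parts (i) and (iii) hold for each outcome, however unlikely it is.

\begin{lemma}[Decomposition into states with sharp order parameter]\label{dec}\mbox{}\\
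Let $\sigma$ be a state on $A$, and measure $B\subset A$. For large $R$:\\
(i) $\mathcal X(y):=\ell^d\sum_{Q\subset B}\sigma_y(|m_Q-y_Q|^2)\le a^2\big(\ell^d\ln(1/\pi(y))+n|B|\big)$, and $\E\mathcal X(Y)\le Ca|B|$.\\
(ii) $\E F_A(\sigma_Y)\le F_A(\sigma)+o(|B|)$.\\
(iii) If $\sigma$ is the Gibbs state of $H_A$, then $F_A(\sigma_y)\le F_A(\sigma)+T'\ln(1/\pi(y))+o(|B|)$.\\
At $T'=0$, the Gibbs state is the normalized projection onto the ground states. The lemma remains true if bounded multiples of $\ell^d\hat u(Q)$, for finitely many fixed $u$, are added to the cell terms.
\end{lemma}

\begin{proof}
By (\ref{gauss}) and asymptotic commutativity, $\|V_{Q,y}^*e^{|m_Q-y|^2/a^2}V_{Q,y}\|\le e^n$ for large $R$. Jensen's inequality gives
\[
\exp\big(\mathcal X(y)/(a^2\ell^d)\big)\le\sigma_y\Big(\prod_{Q\subset B}e^{|m_Q-y_Q|^2/a^2}\Big)\le e^{n|B|/\ell^d}/\pi(y).
\]
Counting the outcomes gives $\E\ln(1/\pi(Y))\le n\ell^{-d}|B|\ln(3/a)$. This proves (i).

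Next, we claim that
\begin{equation}\label{conj}
\|V_yH_AV_y^{-1}-H_A\|=o(|B|).
\end{equation}
Each term is conjugated only by the factors of the cells that it meets. By asymptotic commutativity, a cell term changes by $o(\ell^d)$ and a gradient term by $o(\ell^d)\bar J_{QQ'}$. The norm of a remainder is multiplied by at most a constant depending on $a$. Summing over the terms that meet $B$ gives (\ref{conj}).

The state $\tilde\sigma_y:=\sigma^{1/2}V_y^*V_y\sigma^{1/2}/\pi(y)$ has the same spectrum as $\sigma_y$, and $\sigma=\E\tilde\sigma_Y$. Hence $S(\sigma)\le\E S(\sigma_Y)+\E\ln(1/\pi(Y))$. Also $\E\,\sigma_Y(V_YH_AV_Y^{-1})=\sigma(H_A)$. With (\ref{conj}), this proves (ii).

In (iii), $\sigma$ commutes with $H_A$, so $\tilde\sigma_y(H_A)=\sigma_y(V_yH_AV_y^{-1})$. Thus $F_A(\sigma_y)=F_A(\tilde\sigma_y)+o(|B|)$. Moreover $\tilde\sigma_y\le\sigma/\pi(y)$. If $T'>0$, the operator monotonicity of the logarithm yields
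\[
F_A(\tilde\sigma_y)-F_A(\sigma)=T'\,\mathrm{Trace}\,\tilde\sigma_y(\ln\tilde\sigma_y-\ln\sigma)\le T'\ln(1/\pi(y)).
\]
If $T'=0$, then $\tilde\sigma_y$ is supported on ground states and the left side vanishes.
\end{proof}

\subsection{The approximating Hamiltonian: proof of Theorem \ref{kac}}

For $c\in\M$, let $\xi_c$ be the restriction to a cell of any state in $\Omega(c)$. Define the classical cost of a profile by
\begin{equation}\label{E}
\mathcal E_B(y):=\ell^d\sum_{Q\subset B}G(y_Q)+\frac\gamma2\ell^d\sum_{Q,Q'\subset B}\bar J_{QQ'}|y_Q-y_{Q'}|^2 .
\end{equation}

\begin{lemma}[Local mean--field bounds]\label{mf}\mbox{}\\
(i) $\p'=\p_\infty+o(1)$.\\
(ii) $F_Q(\xi_c)\le o(\ell^d)$ and $\xi_c(|m_Q-c|^2)=o(1)$, uniformly in $c\in\M$ and in $\xi_c$.\\
(iii) For every state $\sigma$ and every profile $y$, we have $F_B(\sigma)\ge-o(|B|)$ and
\[
F_B(\sigma)\ge\tfrac13\mathcal E_B(y)-C\ell^d\sum_{Q\subset B}\sigma(|m_Q-y_Q|^2)-o(|B|).
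\]
\end{lemma}

\begin{proof}
Put $\Delta:=\p'-\p_\infty$. Copy $\sigma_Q$ into all cells, average over translations, and use the result as a trial state for $p(c)$. Completing the square gives, for $c\in[-1,1]^n$,
\begin{equation}\label{one}
\ell^{-d}F_Q(\sigma)\ge\Delta+G(c)-\gamma\,\sigma(|m_Q-c|^2)-o(1).
\end{equation}
Measure $Q$ and apply (\ref{one}) to $\sigma_Y$ with $c=Y$. By Lemma \ref{dec}(i),(ii), $\ell^{-d}F_Q(\sigma)\ge\Delta-Ca-o(1)$. The left side does not involve $a$, so the term $Ca$ can be dropped.

On the other hand, the entropy per site of $\xi_c$ is at least the entropy density of the state it comes from. With the gap equation (\ref{gap}), this gives
\[
\ell^{-d}F_Q(\xi_c)\le\Delta-\gamma\,\xi_c(|m_Q-c|^2)+o(1).
\]
Comparing the two bounds, we find $\xi_c(|m_Q-c|^2)=o(1)$.

On a cube $\Lambda$, (\ref{cells}) now gives $\min F_\Lambda\ge(\Delta-o(1))|\Lambda|$. A product of copies of $\xi_c$ gives $\min F_\Lambda\le(\Delta+o(1))|\Lambda|$. By (\ref{zero}), $\Delta=o(1)$. This proves (i), (ii) and the first part of (iii). The second part follows from (\ref{cells}), (\ref{one}) and the operator inequality
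\[
\tfrac13|y_Q-y_{Q'}|^2\le|m_Q-m_{Q'}|^2+|m_Q-y_Q|^2+|m_{Q'}-y_{Q'}|^2 .
\]
\end{proof}

For an even, self--adjoint local observable $O$ and $s>0$, let $p_s(c)$ be $p(c)$ with $\Phi$ replaced by $\Phi-sO$. Here $O$ stands for the sum of its translates. Let $\omega_{s,c}$ be a corresponding minimizer. Then
\begin{equation}\label{tangent}
p_s(c)-p(c)\le s\,\omega_{s,c}(O).
\end{equation}
By lower semicontinuity, the limit points of $\omega_{s,c}$ as $s\to0$ and $c\to c'$ lie in $\Omega(c')$.

\medskip
\begin{proof}[Proof of Theorem \ref{kac}]
The pressure converges by Lemma \ref{mf}(i). Since $r_0$ is arbitrary, this also holds for $\Phi-sO$. An equilibrium state $\omega$ satisfies $s\,\omega(O)\le\p_R(\Phi'-sO,T')-\p'$. Let $c_s$ maximize $p_s(c)-\gamma|c|^2$. Every limit point $\omega_\infty$ of equilibrium states then obeys
\[
s\,\omega_\infty(O)\le p_s(c_s)-p(c_s)\le s\,\omega_{s,c_s}(O).
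\]
As $s\to0$, the points $c_s$ accumulate in $\M$. Hence $\omega_\infty(O)$ is at most the supremum of $\omega(O)$ over $\bigcup_{c\in\M}\Omega(c)$. The Hahn--Banach theorem concludes the proof.
\end{proof}

From now on we assume (H).

\begin{lemma}[Separation of the phases]\label{sep}\mbox{}\\
For each $i$ there is a self--adjoint local observable $O_i$ with $\omega(O_i)>3/4$ on $\Omega_i$ and $\omega(O_i)<1/4$ on all other phases.
\end{lemma}

\begin{proof}
Take a real polynomial $u$ within $1/8$ of $1$ on $\M_i$, and within $1/8$ of $0$ on the other wells. Let $O_i$ be the self--adjoint part of $u(m_Q)$, with any ordering of the factors. By Lemma \ref{mf}(ii) and the Cauchy--Schwarz inequality, $\omega(O_i)\to u(c)$ as $\ell\to\infty$, uniformly in $c\in\M$ and $\omega\in\Omega(c)$. Fix one large cube $Q$.
\end{proof}

\subsection{Labels and surface tension}

Choose $\rho_0>0$ such that $j>0$ on $[-2\rho_0,2\rho_0]^d$, and put $r:=\ell\lfloor\rho_0R/\ell\rfloor$. All terms of the Hamiltonian have diameter at most $Cr$. Let $\delta=1/k$ with $k$ a large integer, let $w:=k^3$, and let $K$ be a large multiple of $2w$. We always take $a\le\delta/K$.

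We group the cells into three nested grids of cubes:
\[
\text{\emph{tiles} of side } r,\qquad\text{\emph{boxes} of side } wr,\qquad\text{\emph{blocks} of side } L:=Kr .
\]
Distances are taken in the maximum norm. Two cubes of a grid \emph{touch} if they share at least a corner, and connectedness refers to this relation. We write $\#A$ for the number of blocks in $A$. The unit of surface energy is
\[
\Sigma:=rL^{d-1}=L^d/K .
\]
Since $K$ is fixed before $R$, an error $o(L^d)$ is also $o(\Sigma)$.

Let $3\kappa$ be the smallest distance between two wells. Given a profile $y$, a box is \emph{$i$--flat} if, for some $c\in\M_i$, the average of $|y_Q-c|^2$ over its cells is at most $w^{-2}$. A block $D$ has \emph{label} $\vartheta_D=i$ if all but a fraction $\delta$ of its boxes are $i$--flat. For small $\delta$ there is at most one such $i$. If there is none, we set $\vartheta_D=0$.

Let $u_i:=\mathrm{dist}(\cdot,\M_i)$, and let $U_i(D)$ be the average of $u_i(y_Q)$ over the cells of $D$. For small $\delta$,
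\begin{equation}\label{U}
U_i(D)\le C\delta\quad\text{if }\vartheta_D=i,\qquad U_i(D)\ge\kappa\quad\text{if }\vartheta_D\notin\{0,i\}.
\end{equation}

\begin{lemma}[Cost of a defect]\label{tension}\mbox{}\\
There is a constant $C_0$ such that the following holds with $\tau:=C_0^{-1}\delta^{(d-1)/d}$, for small $\delta$, large $K$ and large $R$. Let $B$ be a block, or the union of two blocks with a common face. If $\mathcal E_B(y)\le\tau\Sigma$, then $\vartheta$ is constant and non--zero on $B$.
\end{lemma}

This classical estimate is proved in Section \ref{s6}. Its point is that $\tau\gg\delta$, whereas all the surface errors below are $O(\delta)$.

\subsection{Copying a state from a region of arbitrary shape}

For a finite union $A$ of blocks, let $\partial A$ be the set of pairs $(D,D')$ of touching blocks with $D\subset A$ and $D'\not\subset A$. A state in a single phase cannot do much better than the bulk pressure, whatever the shape of $A$:

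\begin{lemma}[Free energy of a single phase]\label{copy}\mbox{}\\
There is a constant $C_1$ such that the following holds for small $\delta$, large $R$, and $(\Phi',T')$ near $(\Phi,T)$. Let $\rho$ be a state on $A$, and suppose that for some $i\geq1$ we have $\PP_\rho(\vartheta_D\ne i)\le\delta$ for every block $D\subset A$. Then
\[
F_A(\rho)\ge-C_1\delta\,\Sigma\,|\partial A| .
\]
\end{lemma}

\begin{proof}
We fill a large cube $\Lambda$ of blocks with pieces of copies of $\rho$, and then repair the seams.

\smallskip
\noindent\textit{Step 1: the pieces.} Consider the translates $A+z$, $z\in L\Z^d$, that meet $\Lambda$. Each carries a translate $\rho_z$ of $\rho$. Put them in a uniformly random order, and assign each block of $\Lambda$ to the first translate containing it. This partitions $\Lambda$ into \emph{pieces} $W_z\subset A+z$. Let $\Xi$ be the union of the blocks of $\Lambda$ that touch a block of another piece. In this step, $\E$ refers to the random order.

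Each block lies in exactly $\#A$ translates, so it is assigned to a given one of them with probability $1/\#A$. For two touching blocks, at most $|\partial A|$ translates contain exactly one of them. Hence
\begin{equation}\label{seam}
\E\,\#\Xi\le3^d\,\#\Lambda\,|\partial A|/\#A .
\end{equation}

Suppose that $A+z\subset\Lambda$. We compare $\E F_{W_z}(\rho_z)$ with $F_A(\rho)/\#A$, term by term.
\begin{itemize}
\item A cell term is retained with probability exactly $1/\#A$, and $\E|W_z|=|A|/\#A$.
\item A gradient term is positive and is retained with probability at most $1/\#A$.
\item By (\ref{shearer}), $\E S((\rho_z)_{W_z})\ge S(\rho)/\#A$.
\item A remainder meeting a block $D$ is retained with a probability that differs from $1/\#A$ by at most $\PP(D\subset W_z\cap\Xi)$.
\end{itemize}
The translates not contained in $\Lambda$ only contribute a boundary term $e_\Lambda$, with $e_\Lambda/\#\Lambda\to0$ at fixed $A$ and $R$. Therefore
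\begin{equation}\label{pieces}
\E\sum_zF_{W_z}(\rho_z)\le\frac{\#\Lambda}{\#A}F_A(\rho)+o(L^d)\,\E\,\#\Xi+e_\Lambda .
\end{equation}
We shall prove that, for each realization of the pieces,
\begin{equation}\label{repair}
\min_\sigma F_\Lambda(\sigma)\le\sum_zF_{W_z}(\rho_z)+C\delta\Sigma\,\#\Xi .
\end{equation}
The lemma then follows from (\ref{zero}) and (\ref{seam})--(\ref{repair}) by letting $\Lambda$ grow.

\smallskip
\noindent\textit{Step 2: where to cut.} Fix the pieces. From now on, $\E$ refers to measurements in the product of the states $(\rho_z)_{W_z}$. The \emph{depth} of a box is its distance, in the grid of boxes, to the nearest box of another piece. For $1\le t\le K/(2w)$, let $Z_t$ be the union of the boxes of depth at most $t$. Let $\mathcal R_t$ be the set of boxes of depth $t+1$, and let $N_t$ be the number of these that are not $i$--flat.

The sets $\mathcal R_t$ are disjoint, and their boxes lie in $\Xi$, as does $Z_t$. In each block, the expected fraction of boxes that are not $i$--flat is at most $2\delta$. Averaging over $t$, we can fix a value for which
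\begin{equation}\label{depth}
\delta|\mathcal R_t|+\E N_t\le6\delta\,(K/w)^{d-1}\#\Xi .
\end{equation}
Write $Z:=Z_t$ and $W:=\Lambda\setminus Z$, and call $\mathcal R_t$ the \emph{rim}. Every box of $W$ that touches $Z$ is in the rim.

Let $\sigma$ be the product of the restrictions of the $\rho_z$ to $W_z\setminus Z$. No term of the Hamiltonian joins two of these sets. By (\ref{cut}) and Lemma \ref{mf}(iii),
\[
F_W(\sigma)=\sum_zF_{W_z\setminus Z}(\rho_z)\le\sum_zF_{W_z}(\rho_z)+o(|\Xi|).
\]
Now measure the rim. By Lemma \ref{dec}(ii), the same upper bound holds for $\E F_W(\sigma_Y)$.

\smallskip
\noindent\textit{Step 3: a profile in the gap.} For a box $b$ of the rim, let $c_b\in\M_i$ be a point that shows $b$ to be $i$--flat. If there is none, take any point of $\M_i$. Fix $c_*\in\M_i$. By (H), there are $C$--Lipschitz maps $\varphi_b:[0,\infty)\to\M_i$ with $\varphi_b(0)=c_b$ and $\varphi_b=c_*$ on $[1,\infty)$.

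For a cell $Q\subset Z$, let $b(Q)$ be a box of $W$ nearest to its center, at distance $\mathrm d(Q)$. If $\mathrm d(Q)\le3kr$, then $b(Q)$ is in the rim, and we put
\[
y_Q:=\varphi_{b(Q)}\big(\mathrm d(Q)/(kr)\big).
\]
Otherwise, or if $W$ is empty, put $y_Q:=c_*$. On the rim, put $y_Q:=Y_Q$. We claim that
\begin{equation}\label{fill}
\ell^d\sum_{Q\subset Z}\sum_{Q'\subset\Lambda}\bar J_{QQ'}|y_Q-y_{Q'}|^2\le Cw^{d-1}r^d\big(\delta|\mathcal R_t|+N_t\big).
\end{equation}
Only cells $Q'$ of $Z$ or of the rim occur in this sum. Since $k$ is large, only cells $Q$ within distance $2kr$ of a rim box $b$ contribute. For each $b$, these cells fill a volume at most $Ckw^{d-1}r^d$.

Those within distance $4kr$ of a $(d-2)$--dimensional face of the grid of boxes fill a volume at most $Ck^2w^{d-2}r^d=C\delta w^{d-1}r^d$. For them we bound $|y_Q-y_{Q'}|$ by a constant.

For any other such $Q$, the ball of radius $4kr$ around its center meets just two boxes, its own and $b$. There are two cases.
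\begin{itemize}
\item If $Q'\subset Z$, then $b(Q')=b(Q)=b$ and $|y_Q-y_{Q'}|\le C/k$. These pairs contribute at most $C\delta w^{d-1}r^d$.
\item If $Q'\subset b$, then $Q$ is within distance $Cr$ of $b$, so these pairs contribute at most $Cw^{d-1}r^d$. Moreover $|y_Q-c_b|\le C/k$. If $b$ is $i$--flat, the bound therefore improves to $C(k^{-2}w^{d-1}+w^{d-2})r^d\le C\delta w^{d-1}r^d$.
\end{itemize}
This proves (\ref{fill}).

\smallskip
\noindent\textit{Step 4: the trial state.} Take $\sigma':=\sigma_Y\otimes\bigotimes_{Q\subset Z}\xi_{y_Q}$. By Lemma \ref{mf}(ii), $F_\Lambda(\sigma')$ is at most $F_W(\sigma_Y)+o(|Z|)$ plus the expectation of the gradient terms that meet $Z$. For these terms we use
\[
|m_Q-m_{Q'}|^2\le3\big(|y_Q-y_{Q'}|^2+|m_Q-y_Q|^2+|m_{Q'}-y_{Q'}|^2\big).
\]
By (\ref{depth}) and (\ref{fill}), the first summand contributes on average at most $C\delta\Sigma\,\#\Xi$. By Lemmata \ref{dec}(i) and \ref{mf}(ii), the other two contribute on average at most $(Ca+o(1))|\Xi|$. Since $aL^d\le\delta\Sigma$, we obtain (\ref{repair}).
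\end{proof}

\subsection{Domains of optimal shape and their contours}

A \emph{domain} is a pair $(A,\zeta)$. Here $A$ is a finite non--empty union of blocks, and $\zeta$ assigns a label in $\{1,\dots,q\}$ to each block outside $A$, with equal labels on touching blocks. Since $d\ge2$, the complement of $A$ has one infinite component. Its label is the \emph{label at infinity}.

Let $\hat U_i(D)\geq0$ be the average of $\hat u_i(Q)$ over the cells of $D$. We impose the boundary condition by a penalty:
\[
F_{A,\zeta}(\sigma):=F_A(\sigma)+\Sigma\sum_{(D,D')\in\partial A}\sigma\big(\hat U_{\zeta(D')}(D)\big),\qquad F(A,\zeta):=\min_\sigma F_{A,\zeta}(\sigma).
\]
The function $u_i$ is $1$--Lipschitz. By (\ref{gauss}) and asymptotic commutativity,
\[
\pm\big(\hat u_i(Q)-u_i(y_Q)\big)\le Ca+\delta+\delta^{-1}|m_Q-y_Q|^2+o(1).
\]
Since $a\le\delta$ and $K\ge1/\delta$, it follows that for large $R$, every state and every profile,
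\begin{equation}\label{pen}
\Sigma\,\big|\sigma(\hat U_i(D))-U_i(D)\big|\le C\delta\Sigma+\ell^d\sum_{Q\subset D}\sigma(|m_Q-y_Q|^2).
\end{equation}

Put $\eta:=2C_1\delta$. For a cube $\Lambda$ of blocks, define
\begin{equation}\label{cheeger}
\mathrm v_\Lambda:=\min_{(A,\zeta):\,A\subset\Lambda}\frac{F(A,\zeta)+\eta\Sigma|\partial A|}{|A|}.
\end{equation}
The minimum is over a finite set, and a minimizer is called \emph{optimal}. This is an analogue of Cheeger's isoperimetric problem. Taking $A=\Lambda$ and using (\ref{zero}), we get $\limsup_\Lambda\mathrm v_\Lambda\le0$ at fixed $R$. We only consider cubes so large that $\mathrm v_\Lambda L^d\le\eta\Sigma$.

Extend the labels of a profile on $A$ by setting $\vartheta:=\zeta$ outside $A$. A block, inside or outside $A$, is \emph{correct} if it has a non--zero label which is shared by all blocks touching it. \emph{Contours} are the connected components of the finite set of incorrect blocks.

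\begin{lemma}[Peierls estimate in an optimal domain]\label{peierls}\mbox{}\\
Choose $\delta$ small, then $K$ large, then $a$ small. Let $R$ be large and $(\Phi',T')$ near $(\Phi,T)$. Let $(A,\zeta)$ be optimal, and let $\rho$ be the Gibbs state that minimizes $F_{A,\zeta}$. Then every finite connected set $\Gamma$ of blocks satisfies
\[
\PP_\rho(\Gamma\text{ is a contour})\le e^{-N\#\Gamma},\qquad N:=(L/\ell)^d .
\]
\end{lemma}

\begin{proof}
Let $B$ be the union of the blocks of $A$ within two steps of $\Gamma$, so that $\#B\le5^d\#\Gamma$. The event depends only on the profile in $B$. Fix a profile $y$ on $B$ for which it occurs. Write $\sigma:=\rho_y$, $\pi:=\pi(y)$ and $\mathcal X:=\mathcal X(y)$.

\smallskip
\noindent\textit{Step 1: the regions left by the contour.} Let $G_0,G_1,\dots$ be the components of the complement of $\Gamma$. The blocks of $G_l$ that touch $\Gamma$ are correct, and they form a connected set (Section \ref{s7}). So they have a common non--zero label $i_l$.

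Put $A_l:=A\cap G_l$. Let $\zeta_l:=\zeta$ on $G_l\setminus A$, and $\zeta_l:=i_l$ outside $G_l$. Touching blocks outside $A_l$ have equal labels, so $(A_l,\zeta_l)$ is a domain unless $A_l$ is empty. We omit the empty ones. We have
\[
\sum_l|\partial A_l|\le|\partial A|+3^d\#\Gamma,\qquad \sum_l|A_l|=|A|-|A\cap\Gamma| .
\]
Each $(A_l,\zeta_l)$ competes in (\ref{cheeger}), and $(A,\zeta)$ attains the minimum. Hence
\begin{equation}\label{opt}
\sum_lF(A_l,\zeta_l)\ge\mathrm v_\Lambda\sum_l|A_l|-\eta\Sigma\sum_l|\partial A_l|\ge F(A,\zeta)-C\delta\Sigma\,\#\Gamma .
\end{equation}

No term of the Hamiltonian joins two of the sets $A_l$. By (\ref{cut}) and subadditivity of the entropy,
\begin{align}
F_{A,\zeta}(\sigma)\ge{}&\sum_lF_{A_l,\zeta_l}(\sigma)+F_{A\cap\Gamma}(\sigma)+\Sigma\sum_{(D,D')\in\partial A,\ D\in\Gamma}\sigma\big(\hat U_{\zeta(D')}(D)\big)\notag\\
&-\Sigma\sum_l\sum_{(D,D')\in\partial A_l,\ D'\in\Gamma}\sigma\big(\hat U_{i_l}(D)\big)-o(|B|).\label{split}
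\end{align}
In the last sum $\vartheta_D=i_l$. By (\ref{U}) and (\ref{pen}), the subtracted penalty is at most $C\delta\Sigma\#\Gamma+C\mathcal X$.

\smallskip
\noindent\textit{Step 2: the cost of the contour.} In the cube of $3^d$ blocks centered at any block of $\Gamma$, one finds at least one of the following:
\begin{itemize}
\item a block of $A$ with label $0$;
\item two blocks of $A$ with a common face and different labels;
\item a pair $(D,D')\in\partial A$ with different non--zero labels.
\end{itemize}
The blocks involved are incorrect, so they belong to $\Gamma$. In the first two cases, their cost $\mathcal E$ exceeds $\tau\Sigma$ by Lemma \ref{tension}. In the third case, $U_{\zeta(D')}(D)\ge\kappa\geq\tau$ by (\ref{U}). We can select at least $\#\Gamma/C$ disjoint defects of these kinds.

By Lemma \ref{mf}(iii) and (\ref{pen}), the second and third terms on the right of (\ref{split}) thus add up to at least
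\[
(\tau/C-C\delta)\Sigma\,\#\Gamma-C\mathcal X-o(|B|).
\]
Choose $\delta$ so small that $\tau$ dominates the multiples of $\delta$ here and in Step 1. Then (\ref{opt}) and (\ref{split}) give
\begin{equation}\label{excess}
F_{A,\zeta}(\sigma)-F(A,\zeta)\ge C^{-1}\tau\Sigma\,\#\Gamma-C\mathcal X .
\end{equation}

\smallskip
\noindent\textit{Step 3: from free energy to probability.} By Lemma \ref{dec}(iii), the left side of (\ref{excess}) is at most $T'\ln(1/\pi)+o(|B|)$. Bound $\mathcal X$ by Lemma \ref{dec}(i), and note that $T'\le a^2\ell^d$ for large $R$. Since $\Sigma=N\ell^d/K$, we get
\[
\ln(1/\pi)\ge\Big(\frac{\tau}{CKa^2}-C\Big)N\#\Gamma .
\]
There are at most $\exp(5^dn\ln(3/a)N\#\Gamma)$ profiles on $B$. For small $a$, summing over them proves the lemma.
\end{proof}

\begin{corollary}[An optimal domain contains a single phase]\label{pure}\mbox{}\\
In the setting of Lemma \ref{peierls}, let $i$ be the label at infinity. For large $R$, we have $\PP_\rho(\vartheta_D\ne i)\le\delta$ for all blocks $D\subset A$.
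\end{corollary}

\begin{proof}
Suppose that $D$ lies in the infinite component of the complement of every contour. Take a path of blocks from $D$ to infinity. If it meets a contour $\Gamma$, then the blocks just before its first visit and just after its last visit lie in that infinite component and touch $\Gamma$. We may join them through blocks which touch $\Gamma$ and lie outside it, and these are correct. Repeating this for each contour gives a path of correct blocks from $D$ to infinity. So $\vartheta_D=i$.

A contour of $l$ blocks that contains or encloses $D$ lies within $l$ steps of $D$. There are at most $C^l$ such connected sets. The probability in question is thus at most $\sum_{l\ge1}(Ce^{-N})^l$, and $N\to\infty$ as $R\to\infty$.
\end{proof}

\subsection{Equilibrium and ground states: proof of Theorems \ref{main} and \ref{first}}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\delta,K,a,R$ and $(\Phi',T')$ as above. None of the conditions on them involves $\Lambda$. Let $(A,\zeta)$ be optimal in $\Lambda$, with Gibbs state $\rho$ and label $i$ at infinity. By Corollary \ref{pure} and Lemma \ref{copy}, and since the penalty is positive,
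\[
-\tfrac\eta2\Sigma|\partial A|\le F_A(\rho)\le F(A,\zeta)=\mathrm v_\Lambda|A|-\eta\Sigma|\partial A| .
\]
Hence $\frac\eta2\Sigma|\partial A|\le\mathrm v_\Lambda|A|$. As $\Lambda$ grows, we conclude that
\begin{equation}\label{folner}
|\partial A|/|A|\to0,\qquad F_A(\rho)/|A|\to0 .
\end{equation}

Extend $\rho$ by the tracial state outside $A$. Put $\omega_\Lambda:=|A|^{-1}\sum_{x\in A}\rho\circ\alpha_x$, where $\alpha_x$ is the translation by $x$. Along a subsequence, $i$ is constant and $\omega_\Lambda$ converges to a state $\omega$. By (\ref{folner}), $\omega\in E_1$, and $\rho(H_A)/|A|$ converges to its energy density.

Fix a cube $\Lambda_0$. Tile $\Z^d$ with translates of $\Lambda_0$, and average over the position of the tiling. Subadditivity and concavity of the entropy, with (\ref{folner}), give
\[
\limsup S(\rho)/|A|\le S(\omega_{\Lambda_0})/|\Lambda_0| .
\]
So $\limsup S(\rho)/|A|\le\tilde S(\omega)$. By the second limit in (\ref{folner}), $\omega$ is an equilibrium state.

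It remains to locate $\omega$. Let $O$ and $s$ be as in (\ref{tangent}). Let $\bar O_Q$ be $\ell^{-d}$ times the sum of the translates of $O$ supported in $Q$. The derivation of (\ref{one}), applied to $\Phi-sO$, gives for $c\in\M_i$
\[
\ell^{-d}F_Q(\sigma)\ge s\,\sigma(\bar O_Q)-\big(p_s(c)-p(c)\big)-\gamma\,\sigma(|m_Q-c|^2)-o(1).
\]
Measure all of $A$. Apply this inequality to $\sigma=\rho_Y$, with $c$ a point of $\M_i$ nearest to $Y_Q$, and average over $Y$ and over the cells.

By Corollary \ref{pure}, the mean of $|Y_Q-c|^2$ is at most $C\delta$. By asymptotic commutativity, $\E\rho_Y(\bar O_Q)=\rho(\bar O_Q)+o(1)$. Using (\ref{cells}), Lemma \ref{dec}(i),(ii) and (\ref{folner}), we arrive at
\begin{equation}\label{locate}
\omega(O)\le s^{-1}\max_{c\in\M_i}\big(p_s(c)-p(c)\big)+s^{-1}\big(C\delta+o(1)\big).
\end{equation}
By (\ref{tangent}), the upper limit of the first term as $s\to0$ is at most $\max_{\omega'\in\Omega_i}\omega'(O)$.

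By the Hahn--Banach theorem and compactness, there are $\epsilon>0$ and a finite family of observables $O$ with the following property, for every $i$: a state $\omega\in E_1$ lies in $\OO_i$ as soon as $\omega(O)\le\max_{\omega'\in\Omega_i}\omega'(O)+\epsilon$ for the whole family. Choose $s$ small, then $\delta$, $K$ and $a$, and finally $R_0$ and $\mathcal N$. Then (\ref{locate}) gives $\omega\in\OO_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{first}]
Take $O_i$ from Lemma \ref{sep}. Shrink the neighborhoods so that they are closed and disjoint, and so that $\omega(O_i)\ge3/4$ on $\OO_i$. Apply Theorem \ref{main} to them.

Choose $0<t_0\le\epsilon$ so small that the given path stays in the interior of $\mathcal N$ for $|t|\le t_0$. By the crossing condition and compactness, we may also require the following. At $t=\pm t_0$, every state of $\Omega(c)$ with $c\in\M(\Phi_t,T_t)$ satisfies $\omega(O_i)\le1/3$ for all $i\notin I_\pm$.

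Apply Theorem \ref{kac} at these two parameters. For large $R$ and small $\epsilon'$, no equilibrium state at the point $\pm t_0$ of the perturbed path lies in a set $\OO_i$ with $i\notin I_\pm$.

Let $\mathcal T_i$ be the set of $t\in[-t_0,t_0]$ at which the perturbed path has an equilibrium state in $\OO_i$. At fixed $R$, limits of equilibrium states are equilibrium states, so $\mathcal T_i$ is closed. These sets cover the interval by Theorem \ref{main}. None contains both endpoints, because $I_-\cap I_+=\emptyset$. Since the interval is connected, two of them intersect.
\end{proof}

\section{Analysis of the variational problems}\label{s6}

\noindent\textbf{1.} We first prove Lemma \ref{tension}. If $Q$ and $Q'$ lie in the same tile or in touching tiles, then $\bar J_{QQ'}\ge C^{-1}(\ell/r)^d$. Let $b$ be a cube made of a fixed number of tiles. Then $r^{-d}\mathcal E_b(y)$ controls both the variance of $y$ and the mean of $G(y_Q)$ over $b$, uniformly in $R$. The function $G$ is continuous and vanishes only on $\M$. Hence, if $r^{-d}\mathcal E_b(y)$ is small enough, $y$ is as close as we wish, in mean square over $b$, to a single point of $\M$.

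Say that a tile has \emph{type} $i$ if the mean of $|y_Q-c|^2$ over it is at most $\kappa^2$ for some $c\in\M_i$. Otherwise it has type $0$. By the above, a tile of type $0$ costs at least $r^d/C$. By the triangle inequality, so do two neighboring tiles of different non--zero types.

Assume that $\mathcal E_B(y)\le\tau K^{d-1}r^d$. Then $B$ contains at most $C\tau K^{d-1}$ tiles of type $0$, and at most $C\tau K^{d-1}$ pairs of neighboring tiles of different types. Apply the isoperimetric inequality (\ref{iso}) to each of the $q+1$ types. For small $\tau$, there is an $i\geq1$ such that all but $C\tau^{d/(d-1)}K^d$ tiles have type $i$.

A box that is not flat for any label costs at least $r^d/C(w)$. So there are at most $C(w)K^{d-1}$ such boxes. In an $i'$--flat box, at least half of the tiles have type $i'$, provided $w^{-2}\le\kappa^2/2$. The number of boxes of $B$ that are not $i$--flat is therefore at most
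\[
\big(C\tau^{d/(d-1)}+C(w)w^d/K\big)(K/w)^d .
\]
This is at most $\delta(K/w)^d$ if $C_0$ and then $K$ are large. Every block of $B$ then has label $i$.

\medskip
\noindent\textbf{2.} We prove Theorem \ref{vdw}. With $\nu=\mu+2\gamma c$, the points of $\M$ correspond to the maximizers of
\begin{equation}\label{scalar}
p_0(\nu)+\beta_1\nu+\beta_2\nu^2,\qquad \beta_1:=\mu/(2\gamma),\quad\beta_2:=-1/(4\gamma).
\end{equation}
The maximum is a convex function of $(\beta_1,\beta_2)$, and $(\nu,\nu^2)$ is a subgradient for each maximizer $\nu$. Three distinct points of a parabola are not collinear. So three maximizers give a subdifferential with non--empty interior. Subdifferentials at distinct points have disjoint interiors, hence this happens for at most countably many $(\gamma,\mu)$. We exclude these values of $\gamma$.

Suppose that there are two maximizers $\nu_-<\nu_+$ at $\mu_0$. Then (H) holds. The maximizers of (\ref{scalar}) are at most $\nu_-$ for $\mu<\mu_0$, and at least $\nu_+$ for $\mu>\mu_0$. Thus varying $\mu$ crosses the transition.

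By (\ref{gap}) and Theorem \ref{first}, there are $\mu_R\to\mu_0$ at which two equilibrium states have $\omega(P)\to c_-$ and $\omega(P)\to c_+$. By Theorem \ref{kac}, all limit points of $\omega(P)$ lie in $[c_-,c_+]$. The one--sided derivatives of $\p_R$ are the extreme values of $\omega(P)$ over the equilibrium states, so the theorem follows.

\medskip
\noindent\textbf{3.} In Corollary \ref{fermi}, $p_0'(\nu)$ is the fraction of the Brillouin zone where the dispersion is below $\nu/2$. The dispersion has a non--degenerate saddle at $(\pi,0)$, with energy $4t'$ inside the band. So $p_0''(\nu)\to\infty$ as $\nu\to\nu_*:=8t'$.

For every $\gamma>0$, the function $\nu^2/(4\gamma)-p_0(\nu)$ is therefore strictly above its convex envelope at $\nu_*$. Hence, for some $\mu_0$, (\ref{scalar}) has maximizers $\nu_-<\nu_*<\nu_+$. By (\ref{gap}), $\nu_+-\nu_-=2\gamma(c_+-c_-)\le2\gamma$. For small $\gamma$, both levels $\nu_\pm/2$ lie inside the band. The Fermi surfaces have measure zero, so each $\Omega(c_\pm)$ consists of the corresponding Fermi sea. The corollary follows from item 2 and Theorem \ref{first}.

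\medskip
\noindent\textbf{4.} For Theorem \ref{mott}, take $\Phi=\Phi_\mu$ and $T=0$. The following computation is that of \cite{BP}. Put $x:=\mu-\lambda$ and $g:=(x^2+\gamma^2|c|^2)^{1/2}$. The one--site approximating Hamiltonian has the eigenvalue $-\mu$ on the two singly occupied states. Its other eigenvalues are $-x\pm g$. Hence
\[
\gamma|c|^2-p(c)+\mu=\min\big\{\gamma|c|^2,\ \gamma|c|^2+\lambda-g\big\}.
\]
The assumptions give $0<x_1<\lambda<\gamma/2$. Take $x$ near $x_1$. The first expression has minimum $0$, attained at $c=0$. The second has minimum $(x_1^2-x^2)/\gamma$, attained on the circle $g=\gamma/2$.

At $x=x_1$, the set $\M$ thus consists of the origin and the circle $|c|^2=1/2-\lambda/\gamma$. So (H) holds, and varying $\mu$ crosses the transition. At $c=0$ all sites are singly occupied, because $x_1<\lambda$. On the circle, the density is $1+x_1/g=1+2x_1/\gamma$. Now apply Theorem \ref{first} to the paths obtained by adding the perturbation and raising the temperature.

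\section{Appendix: entropy and lattice geometry}\label{s7}

\noindent\textbf{1.} We use the following facts from \cite[Section 6.2]{BR} for spins and from \cite{AM} for fermions.
\begin{itemize}
\item Translation invariant states are even, and even states on disjoint regions have a product.
\item The entropy is concave, strongly subadditive, and additive on products. It satisfies $S(\sum_y\pi_y\sigma_y)\le\sum_y\pi_y(S(\sigma_y)-\ln\pi_y)$.
\item The entropy density is the limit, and the infimum, of $S(\omega_\Lambda)/|\Lambda|$ over cubes. It is affine and upper semicontinuous.
\item The translation average of a periodic product of copies of $\sigma_Q$ has entropy density $S(\sigma_Q)/|Q|$.
\item The pressure (\ref{pR}) is the limit over cubes of $-|\Lambda|^{-1}\min_\sigma\{\sigma(\mathrm H_\Lambda)-TS(\sigma)\}$. The minimum is attained at the Gibbs state.
\end{itemize}

\noindent\textbf{2.} Let $W$ be a random union of blocks of $A$ which contains each block with the same probability $\theta$. Shearer's inequality states that
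\begin{equation}\label{shearer}
\E S(\rho_W)\ge\theta S(\rho_A).
\end{equation}
To see this, order the blocks of $A$. Strong subadditivity gives
\[
S(\rho_W)\ge\sum_{D\subset W}\big(S(\rho_{A_{\le D}})-S(\rho_{A_{<D}})\big),
\]
and the expectation of the right side telescopes.

\medskip
\noindent\textbf{3.} Let $\mathcal G$ be a rectangular piece of $\Z^d$ whose sides differ by a factor of at most two. If $\mathcal S\subset\mathcal G$ is joined to $\mathcal G\setminus\mathcal S$ by $e$ nearest neighbor edges, then
\begin{equation}\label{iso}
\min\{|\mathcal S|,|\mathcal G\setminus\mathcal S|\}\le C(d)\,e^{d/(d-1)} .
\end{equation}
This is the isoperimetric inequality of the grid; see \cite{BL} for cubes. The case of two cubes with a common face follows by applying it to each of them and to a third cube that overlaps both.

\medskip
\noindent\textbf{4.} Let $\Gamma$ be a connected set of blocks, and let $G_0$ be a component of its complement. Then the blocks of $G_0$ that touch $\Gamma$ form a connected set. We recall the argument, cf.\ \cite{Tim}.

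Let $\mathcal C$ be a component of that set. On ordered pairs of touching blocks, define an antisymmetric function which equals $1$ on pairs from $\Gamma$ to $\mathcal C$, and $0$ on pairs that do not join these two sets. Its sum around any three mutually touching blocks vanishes. Such triangles generate all cycles, so the function is a gradient. Its potential is constant on $\Gamma$ and on $G_0$. The function therefore equals $1$ on every pair from $\Gamma$ to $G_0$, which means that $\mathcal C$ is the whole set.

\end{document}
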